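# An invariant region and nonlinear enhanced dissipation for the one-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exact maximum principle for the isentropic Navier–Stokes equations with constant physical viscosity. It holds for Riemann invariants in which the velocity is replaced by a half-order time average along particle paths. It bounds density and velocity uniformly in time and viscosity, for large data that need not decay. We then show that the nonlinear enhanced dissipation found by Ghoul, Masmoudi and Pacherie for the Burgers equation holds for this system. Arbitrarily large perturbations of a constant state with tails $|x|^{-\alpha}$, $0<\alpha<1$, decay at the sharp rate $t^{-\alpha/(1+\alpha)}$ and have a Burgers profile.

## 1. Results

Let $\gamma>1$ and $\mu>0$. In mass coordinates $x\in\mathbb R$ the equations are
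$$v_t=u_x,\qquad u_t+p_x=\mu(\rho u_x)_x,\qquad \rho=1/v,\quad p=\rho^\gamma/\gamma. \tag{1}$$
We call the data *admissible* if $v_0,u_0$ and all their derivatives are bounded and $\inf v_0>0$. Put
$$\theta=\frac{\gamma-1}2,\qquad \phi=\frac{\rho^\theta}{\theta},\qquad h=u+\mu(\ln\rho)_x .$$
The Riemann invariants of the Euler equations are $\phi\pm u$, and $h$ is the usual effective velocity.

Along each particle path use the clock $S=\mu^{-1}\int_0^t\rho^\gamma\,dt'$. For $S<0$ set $u=h=h_0$ and $\phi=\phi_0$. Define
$$\tilde u(S,x)=\int_0^\infty j(\tau)\,u(S-\tau,x)\,d\tau,\qquad j(\tau)=\frac{e^{-\tau}}{\sqrt{\pi\tau}} .$$
Thus $\tilde u=(1+\partial_S)^{-1/2}u$.

**Theorem A (invariant region).** For admissible data, (1) has a global smooth solution, and everywhere
$$\phi+|\tilde u|\le\mathcal M:=\sup_x\Big(\phi_0+|h_0|+\mu\rho_0^{-\theta}(\partial_xh_0)_+\Big).$$
Moreover
$$\rho+|u|+\mu|(\ln\rho)_x|\le C,\qquad v\le C(\|v_0\|_\infty+t/\mu),$$
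where $C$ depends only on $\gamma$, $\mathcal M$ and $\|u_0\|_\infty$.

For fixed data, $\mathcal M$ tends as $\mu\to0$ to the Euler bound $\sup(\phi_0+|u_0|)$. It also stays bounded when bounded data away from vacuum are mollified at any scale at least $\mu$. All inviscid limits of such solutions therefore have bounded density and velocity.

For the long-time problem we scale to $\mu=1$ and write $n=v-1$, $U=(n,u)$.

**Theorem B (enhanced dissipation).** Let $0<\alpha<1$. Suppose the data are admissible and, for some $A<\infty$,
$$\int_I|U_0|\,dx\le A|I|^{1-\alpha}\quad\text{for every interval }I. \tag{2}$$
Then there is a constant $C$, depending on the data, such that
$$\|U(t)\|_\infty\le C(1+t)^{-\alpha/(1+\alpha)} . \tag{3}$$
Suppose in addition that $|x|^\alpha(u_0-n_0)\to\kappa_\pm$ as $x\to\pm\infty$. Define
$$G(Y)=\int_0^Y\kappa_{\operatorname{sgn}y}|y|^{-\alpha}dy,\qquad \mathcal V(y)=\min_Y\Big\{G(Y)+\frac{2(y-Y)^2}{\gamma+1}\Big\}.$$
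Then at every $y$ where $\mathcal V$ is differentiable, hence outside a countable set,
$$t^{\frac\alpha{1+\alpha}}\,(u-n)\big(t,\,t+y\,t^{\frac1{1+\alpha}}\big)\longrightarrow\mathcal V'(y). \tag{4}$$
In particular (3) is sharp whenever $(\kappa_+,\kappa_-)\ne(0,0)$.

The symmetry $(x,u)\mapsto(-x,-u)$ gives the corresponding profile of $u+n$ near $x=-t$. Condition (2) holds if $|U_0|\le C(1+|x|)^{-\alpha}$. It also holds if $U_0\in L^q$ with $q=1/\alpha$, and the rate is then $t^{-1/(q+1)}$. The linearized equations give only $t^{-\alpha/2}$. For $L^2$ data, for example, the rate improves from $t^{-1/4}$ to $t^{-1/3}$. No smallness, sign condition or finite energy is assumed.

### Previous results

*Enhanced dissipation.* Ghoul, Masmoudi and Pacherie [1, 2] discovered the rate (3) and the discontinuous profiles for the Burgers equation. Their global results use the Hopf–Cole formula, and [2] raises the question of other equations. De Nitti, Ignat and Quirós [3] recently treated $u_t+(|u|^{q-1}u)_x=u_{xx}$. These results are scalar.

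For (1), the large-data theory at finite energy goes back to Kanel' [4]. Sharp asymptotics are known for small localized data [5, 6], and heat-equation rates are known in critical spaces [7]. Glimm and Lax [8] proved nonlinear decay for inviscid $2\times2$ systems with small oscillation. To my knowledge, Theorem B is the first result giving the enhanced rate for a system with physical viscosity, even for small data.

*Uniform bounds.* Invariant regions are classical for artificial viscosity [9] and underlie DiPerna's convergence theorem [10]. For (1), Chen and Perepelitsa [11] identified the absence of natural invariant regions as a main obstacle, and proved convergence to finite-energy Euler solutions without a uniform sup-norm bound. Kang and Vasseur [12] also have to work without one. Theorem A supplies this bound by letting the invariant region depend on the past of each particle.

We do not prove a lower bound for $\rho$ uniform in $\mu$, or BV bounds.

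*Borrowed tools.* We use the effective-velocity energy of Kanel' and Bresch–Desjardins, the weak entropies of [13], and the Varadhan–Bony interaction functional (see [14]). The algebra in §2.2 is in the spirit of the Córdoba–Córdoba inequality. We also use local existence for (1) in Hölder spaces [15], and two interior estimates for uniformly parabolic equations [16, Ch. III]:

- If $u_t=(\rho u_x+f)_x$, then $|u|$ is bounded by a constant times $\|u\|_{L^2}+\|f\|_\infty$.
- If $u_t=(\rho u_x)_x+f$ and $\rho_x$ is bounded, then a Hölder norm of $u_x$ is bounded by a constant times $\|u\|_\infty+\|f\|_\infty$.

By the scaling $(t,x)\mapsto(t/\mu,x/\mu)$, we take $\mu=1$ from now on.

## 2. Proof of Theorem A

### 2.1 A quadratic inequality

Let $m=-j'=(1+\frac1{2\tau})j$ and $(Jf)(\tau)=\int_0^\infty j(\sigma)f(\tau+\sigma)\,d\sigma$. Note that
$$\int_0^\infty je^{-s\tau}d\tau=(1+s)^{-1/2},\qquad \int_0^\infty m\,(1-e^{-s\tau})\,d\tau=s(1+s)^{-1/2}.$$

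**Lemma 1.** Let $d$ be bounded, piecewise continuous and compactly supported in $[0,\infty)$. Put $g(\tau)=\int_0^\tau d$ and $f=J(d-g)$. Define
$$M=\int_0^\infty m\,(f(0)-f(\tau))^2d\tau,\qquad Q=\int_0^\infty j\Big(d^2-\frac{gd}{2\tau}\Big)d\tau .$$
Then $M\le4Q$.

*Proof.* By the Weierstrass theorem, $d$ is a bounded a.e. limit of linear combinations of the functions $e^{-s\tau}$, $s>0$. Along such a sequence $Q$ converges and $f$ converges pointwise. By Fatou's lemma it suffices to treat these combinations.

Integration by parts gives
$$Q=\int_0^\infty j\,g\,(d-\dot d)\,d\tau. \tag{5}$$
For $s,s'>0$ put $a=\sqrt{1+s}$, $b=\sqrt{1+s'}$ and $c=\sqrt{1+s+s'}$. When $d=e^{-s\tau}$ we have $f=(ae^{-s\tau}-1)/s$. Hence the symmetric bilinear forms, evaluated on $e^{-s\tau}$ and $e^{-s'\tau}$, are
$$Q=\frac1{2c}\Big(\frac a{c+a}+\frac b{c+b}\Big),\qquad M=\frac1c\Big(\frac b{c+a}+\frac a{c+b}\Big).$$
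Let $\Sigma=a+b+c$. From $a^2+b^2=c^2+1$ we get $2(c+a)(c+b)=\Sigma^2-1$ and $(a+b-c)\Sigma=2ab+1$. Therefore
$$4Q-M=\frac2{\Sigma^2-1}\left[\frac{2ab+1}{\Sigma}+ab\Big(\frac4c-\frac1{abc}\Big)\right]. \tag{6}$$

We show that this kernel in $(s,s')$ is positive semidefinite. Sums and products of such kernels are positive semidefinite. For $y>0$, the kernel $e^{-yc}$ is the Laplace transform of a positive measure evaluated at $s+s'$. So $e^{-y\Sigma}$ is positive semidefinite, and hence so are
$$\Sigma^{-1}=\int_0^\infty e^{-y\Sigma}dy,\qquad (\Sigma^2-1)^{-1}=\int_0^\infty e^{-y\Sigma}\sinh y\,dy.$$

The remaining kernel $4/c-1/(abc)$ represents the form $4\int jd^2-\int j(Jd)^2$. Cauchy–Schwarz gives
$$(Jd)(\tau)^2\le\sqrt2\int_0^\infty j(\sigma)e^{-\sigma/2}d(\tau+\sigma)^2d\sigma .$$
Also, since $\sin\vartheta\ge2\vartheta/\pi$,
$$\int_0^yj(y-\sigma)j(\sigma)e^{-\sigma/2}d\sigma=\frac{2e^{-y}}\pi\int_0^{\pi/2}e^{-\frac y2\sin^2\vartheta}d\vartheta\le\frac\pi{\sqrt2}\,j(y).$$
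Thus $\int j(Jd)^2\le\pi\int jd^2\le4\int jd^2$, and (6) is positive semidefinite. ∎

### 2.2 The maximum principle

We work on the maximal interval of smooth existence. A prime denotes $\partial_S$, and $\partial_x$ is taken at fixed $t$. From (1),
$$h_t=-p_x=\rho^\gamma(u-h). \tag{7}$$
Consequently
$$u=h+h',\qquad \phi_x=-\theta\phi h',\qquad u_x=-\theta\phi\phi',\qquad S_x=-\gamma(h-h_0).$$
Fix a point with $S>0$. Write
$$[f]=f(S,x)-f(S-\tau,x),\qquad \Lambda f=j*f'=\int_0^\infty m\,[f]\,d\tau .$$
Since $j*j=e^{-\tau}$, we have $h=j*\tilde u$. Thus
$$\phi_x=-\theta\phi\,\Lambda\tilde u. \tag{8}$$

If $X$ denotes the $x$-derivative at fixed $S$, then $\partial_x=X-\gamma(h-h_0)\partial_S$. Apply this to $\tilde u=\int_0^Sj(\tau)u(S-\tau)\,d\tau+h_0\int_S^\infty j$. We obtain
$$\tilde u_x=\int_0^Sj(\tau)\,u_x(S-\tau)\,d\tau-\gamma\int_0^\infty j(\tau)\,[h]\,u'(S-\tau)\,d\tau+\partial_xh_0\int_S^\infty j .$$
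Here $u'$ includes the Dirac mass $u_0-h_0$ at clock time $0$.

Take $d(\tau)=h'(S-\tau)$ in Lemma 1. Then $g=[h]$, $u(S-\tau)=h(S)+d-g$ and $u'(S-\tau)=d-\dot d$. By (5), with $\dot d$ understood as a measure,
$$\tilde u_x=-\frac\theta2\Lambda(\phi^2)-\gamma Q+\partial_xh_0\int_S^\infty j,\qquad M=\int_0^\infty m\,[\tilde u]^2d\tau. \tag{9}$$

Let $r=\phi\pm\tilde u$. Expanding both sides verifies
$$\pm\phi[\tilde u]+\tfrac12[\phi^2]=\phi(S-\tau)[r]+\tfrac12[r]^2-\tfrac12[\tilde u]^2 .$$
Combining this with (8) and (9) gives the exact identity
$$\pm r_x+\theta\int_0^\infty m\Big(\phi(S-\tau)[r]+\tfrac12[r]^2\Big)d\tau+\Big(\gamma Q-\frac{\gamma-1}4M\Big)=\partial_xh_0\int_S^\infty j. \tag{10}$$
The last bracket on the left is nonnegative by Lemma 1.

Fix $T$ in the existence interval and maximize $r-\varepsilon\sqrt{1+x^2}$ over $[0,T]\times\mathbb R$. If the maximum is at $t=0$, then $r=r_0=\phi_0\pm h_0\le\mathcal M$ there.

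Otherwise, at the maximum point, $|r_x|\le\varepsilon$ and $[r]\ge0$ for every $\tau$. Keep only the linear term for $\tau>S$ in (10). Since $\int_S^\infty j\le\int_S^\infty m=j(S)$, we get
$$\theta\phi_0\,(r-r_0)\,j(S)\le(\partial_xh_0)_+\,j(S)+\varepsilon .$$
The clock $S$ is bounded on $[0,T]\times\mathbb R$, so $r\le\mathcal M+C_T\varepsilon$ at that point. Letting $\varepsilon\to0$ proves $\phi+|\tilde u|\le\mathcal M$. Since $h=j*\tilde u$, also $|h|\le\mathcal M$.

### 2.3 The velocity bound and continuation

Let $\mathcal Lf=f_t-(\rho f_x)_x$. Then $\mathcal Lu=\rho^\gamma(u-h)$ and $\rho_x=\rho(h-u)$.

Let $\omega$ be a smooth compactly supported probability density. Let $\chi$ be the compactly supported function whose derivative is the Dirac mass at $0$ minus $\omega$. Put $\Psi=\ln v+\chi*h$, with convolution in $x$. By (7),
$$\Psi_x=u-\omega*h,\qquad \Psi_t=\rho u_x-p+\omega*p .$$
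As $\rho$ and $h$ are bounded,
$$\mathcal L\Psi=\omega*p-p+\rho\,\omega'*h+\rho(u-h)(u-\omega*h)\ge\rho\,(u^2/2-C).$$
The function $\Theta=e^{-(\gamma-1)\Psi}$ is comparable to $\rho^{\gamma-1}$, hence bounded. By convexity, $\mathcal L\Theta\le-(\gamma-1)\Theta\,\mathcal L\Psi$. So
$$\mathcal L(\pm u+\Theta)\le\rho^\gamma(|u|+C-cu^2),$$
which is negative for large $|u|$. The parabolic maximum principle for bounded functions gives $|u|\le\|u_0\|_\infty+C$.

It follows that $(\ln\rho)_x=h-u$ is bounded. Since $\int_x^{x+1}v\le\|v_0\|_\infty+Ct$, the stated bound for $v$ follows too.

On bounded time intervals, $\mathcal L$ is now uniformly parabolic with $\rho_x$ bounded. The gradient estimate bounds $u_x$ in a Hölder norm. Then $v_t=u_x$ and (7) make $\rho$ and $h$ Lipschitz. Schauder estimates and induction bound all derivatives, so the solution is global. ∎

## 3. Large solutions become small

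From now on we assume (2), and constants may depend on the data.

### 3.1 Energy estimates

Let $p_*=1/\gamma$ and $\Pi=\int_1^v(p_*-p)$. Define
$$E=\tfrac14(u^2+h^2)+\Pi,\qquad D=\tfrac12\big(\rho u_x^2+\rho^{\gamma+2}n_x^2\big).$$
By (1) and (7),
$$E_t+\big((p-p_*)u-\tfrac12\rho uu_x\big)_x=-D. \tag{11}$$
Theorem A gives $(p-p_*)^2+(\ln v)^2\le C\Pi$ and $E\le Cv\le C(1+t)$. Hence, for $\zeta=e^{-|x-x_0|/R}$ with $R\ge1$,
$$\frac d{dt}\int\zeta E+\frac12\int\zeta D\le\frac CR\int\zeta E. \tag{12}$$
The energy controls the local $H^1$ norm of $\ln v$. Sobolev's inequality and local boundedness for $u_t=(\rho u_x-p+p_*)_x$ therefore give
$$\sup_{t-1\le s\le t}\int_{x-2}^{x+2}E(s)\le\delta^2\le1\quad\Longrightarrow\quad|U(t,x)|\le C\delta. \tag{13}$$

### 3.2 Entropies that detect large amplitude

An entropy pair satisfies $q_u=-\eta_v$ and $q_v=p'(v)\eta_u$. Examples are $(v,-u)$, $(0,1)$ and the weak pairs of [13]. In mass coordinates, with $\lambda=\frac{1-\theta}{2\theta}>-\frac12$, the weak pairs are
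$$\eta_\psi=\int_{-1}^1\psi(u+s\phi)(1-s^2)^\lambda ds,\qquad q_\psi=\theta\rho\phi\int_{-1}^1s\,\psi(u+s\phi)(1-s^2)^\lambda ds .$$
Since $\rho\phi_x^2\le2D$, they satisfy
$$\eta_t+(q-\rho\eta_uu_x)_x=-\rho u_x(\eta_u)_x=O(\|\psi\|_{C^2}D). \tag{14}$$

Put $\phi_*=1/\theta$ and $d=|u|+|\phi-\phi_*|$. We consider only states obeying the bounds for $\rho$ and $u$ in Theorem A. These may be arbitrarily close to vacuum.

**Lemma 2.** There is $K=K(\gamma)$ with the following property. For every $N$ and all sufficiently small $b>0$, there is a family of couples of real entropy pairs $(\eta_1,q_1),(\eta_2,q_2)$, indexed by a measure space of mass at most $Cb^{-K}$, such that:

1. Each pair is a weak pair with $\|\psi\|_{C^2}\le Cb^{-K}$, possibly plus $(v,-u)$ or $(0,1)$.
2. $|\eta_i|+|q_i|\le Cb^N$ where $d\le b$.
3. The integral of $\eta_1q_2-\eta_2q_1$ over the family is at least $\frac v2\mathbf 1_{d>3b}-Cb\,\mathbf 1_{d>b}-Cb^N$.

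The constant $C$ may depend on $N$, but not on $b$.

*Proof. States near vacuum.* The functionals $\psi\mapsto\partial_u^l\eta_\psi(1,0)$ and $\psi\mapsto\partial_u^lq_\psi(1,0)$, $0\le l\le N$, are linearly independent. Indeed, testing a linear relation on $\psi(y)=e^{i\xi y}$ gives $P_1F+P_2F'=0$, where $P_1,P_2$ are polynomials and $F(\xi)=\int_{-1}^1e^{i\xi s}(1-s^2)^\lambda ds$. The function $F$ is a Bessel function times a power, so it has infinitely many simple zeros. Hence $P_2=0$, and then $P_1=0$.

The entropy equations determine the Taylor jet of a pair from its pure $u$-derivatives. So we can subtract weak pairs from $(v,-u)$ and from $(0,1)$ to obtain two pairs vanishing to order $N$ at $(v,u)=(1,0)$. Let $\Delta_0=\eta_1q_2-\eta_2q_1$ be their determinant. Because $\eta_\psi$ and $vq_\psi$ are bounded, $\Delta_0=v+O(1)$. Thus $\Delta_0\ge v/2$ for $v\ge v_*=v_*(N)$, and $\Delta_0\ge-Cd^N$ everywhere.

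*The remaining states.* Take a cutoff $0\le g\le1$ with $|g^{(l)}|\le C_lb^{-l}$. Let it vanish within distance $2b$ of $\pm\phi_*$ and equal $1$ beyond distance $3b$. Let $(\eta^\xi,q^\xi)$ be the complex weak pair generated by $g(y)e^{i\xi y}$. Then $q^\xi=\theta\rho(-i\partial_\xi\eta^\xi-u\eta^\xi)$. The determinant of its real and imaginary parts is therefore
$$\operatorname{Im}\big(\overline{\eta^\xi}\,q^\xi\big)=-\tfrac12\theta\rho\,\partial_\xi|\eta^\xi|^2. \tag{15}$$

We use the endpoint expansion of Fourier integrals [17, §2.8]. For some integer $L=L(\lambda)\ge1$, some $c_\lambda\ne0$ and all $\kappa\ge1$,
$$\int_{-1}^1f(s)(1-s^2)^\lambda e^{i\kappa s}ds=\kappa^{-\lambda-1}\Big(c_\lambda f(1)e^{i\kappa}+\overline{c_\lambda}f(-1)e^{-i\kappa}+O(\|f\|_{C^L}/\kappa)\Big).$$
Set $\xi_0=b^{-L-1}$. We have three estimates.

- If $v\le v_*$ and $d>3b$, one of $g(u\pm\phi)$ equals $1$. So the mean of $|\eta^\xi|^2$ over $[\xi_0,2\xi_0]$ is at least $c\,\xi_0^{-2\lambda-2}$.
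- For every state, $|\eta^\xi|\le Cb^{-L}(1+\xi\phi)^{-\lambda-1}$. As $2\lambda+2>1/\theta$, this gives $\rho|\eta^\xi|^2\le Cb^{-2L}\xi^{-1/\theta}$.
- If $d\le b$, then $g(u+s\phi)$ vanishes for $1-|s|\le cb$. Repeated integration by parts shows that $\eta^\xi$ and $q^\xi$ are smaller than any power of $b$, uniformly for $\xi\ge\xi_0$.

Choose $\xi_2\ge2\xi_0$ to be a power of $1/b$, independent of $N$, so large that $\xi_0^{2\lambda+2}\rho|\eta^{\xi_2}|^2\le Cb^2$. Integrate (15) over $[\xi_1,\xi_2]$, average over $\xi_1\in[\xi_0,2\xi_0]$, and multiply by $b^{-1}\xi_0^{2\lambda+2}$.

The result is at least $-Cb$ everywhere. It is at least $c/b$ on $\{v\le v_*,\,d>3b\}$, and it is $O(b^N)$ on $\{d\le b\}$. Adding $\Delta_0$ proves the lemma. ∎

**Proposition 3.** There is $\sigma_0>0$ such that, for all large $t$ and all $x_0$, some $t_1\in[t/4,t/2]$ satisfies
$$\int_x^{x+1}E(t_1)\le t^{-\sigma_0}\qquad\text{whenever }|x-x_0|\le t^{1+\alpha}.$$

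*Proof.* Put
$$R=t^{1+\alpha},\qquad \varepsilon=t^{-\alpha^2},\qquad b=\varepsilon^{1/(12K+4)},\qquad \zeta=e^{-|x-x_0|/R}.$$
Integration by parts gives $\int\zeta(\partial_xn_0)^2\le C\int\zeta|n_0|$. So (2) and (12) imply
$$\sup_{s\le t}\int\zeta E(s)+\int_0^t\!\!\int\zeta D\le CR^{1-\alpha}=C\varepsilon t .$$
Define $\zeta_i=\zeta^{2^i}$, $\tau_i=b^it$ and
$$B_i(s)=\int\zeta_i\,v\,\mathbf 1_{d>3^ib}\,dx,\qquad \mathcal D(s)=\int\zeta D\,dx .$$
Let $i_*$ be the first index with $\tau_{i_*}<1$. It does not depend on $t$. Fix $N$ so large that all contributions containing $b^N$ below are $O(t^{-2})$. We omit them.

*Claim.* For each $i\le i_*$ there is an interval $I_i\subset[t/4,t/2]$, of length comparable to $\tau_i$, on which the mean of $B_i$ is $O(\sqrt\varepsilon\,\tau_i)$ and the mean of $\mathcal D$ is $O(\varepsilon)$.

For $i=0$ this follows from $v\mathbf 1_{d>b}\le CE/b^2$. Assume it for some $i<i_*$, and write $\tau=\tau_i\ge1$. Choose $s'$ and $s''$ in the first and last thirds of $I_i$, with $B_i\le C\sqrt\varepsilon\,\tau$ at both times.

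Apply Lemma 2 with $3^ib$ in place of $b$. For each pair put $\tilde q=q-\rho\eta_uu_x$ and $f=(\zeta_i\eta)_t+(\zeta_i\tilde q)_x$. By (14),
$$\|f(s)\|_1\le Cb^{-K}\Big(\mathcal D+\frac{B_i+1}R\Big),\qquad\text{so}\qquad\int_{s'}^{s''}\|f\|_1\,ds\le Cb^{-K}\varepsilon\tau .$$

The primitive $\int_{-\infty}^x\zeta_i\eta$ is $O(b^{-K}\tau)$ throughout $[s',s'']$. To see this, first bound its average over a unit interval by integrating the equation from $s'$. The primitive differs from this average by at most $Cb^{-K}\int_x^{x+1}\zeta_iv$, which is $O(b^{-K}\tau)$ because $v_t=u_x$.

Now differentiate $\iint_{x<y}(\zeta_i\eta_1)(x)\,(\zeta_i\eta_2)(y)\,dx\,dy$ in time. The derivative is $\int\zeta_i^2(\eta_1\tilde q_2-\eta_2\tilde q_1)$, plus integrals of $f_1,f_2$ against primitives. After integration over $[s',s'']$, the endpoint terms and the terms with $f$ are $O(b^{-2K}\varepsilon\tau^2)$. By Cauchy–Schwarz, the viscous parts of $\tilde q$ contribute at most
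$$Cb^{-2K}\int_{s'}^{s''}(B_i\mathcal D)^{1/2}ds\le Cb^{-2K}\varepsilon^{3/4}\tau^{3/2}.$$
Integrating over the family of Lemma 2 gives
$$\int_{s'}^{s''}B_{i+1}\le Cb\int_{s'}^{s''}B_i+Cb^{-3K}\varepsilon^{3/4}\tau^2\le Cb\sqrt\varepsilon\,\tau^2 .$$
Divide $[s',s'']$ into equal intervals of length comparable to $b\tau$. By Chebyshev's inequality, one of them can serve as $I_{i+1}$. This proves the claim.

At some $t_1\in I_{i_*}$ we have $B_{i_*}\le C\sqrt\varepsilon$ and $\mathcal D\le C\varepsilon$. On $\{d\le3^{i_*}b\}$ we have $E\le C(b^2+D)$, and elsewhere $E\le Cv$. So the local energy in the statement is $O(b^2)$. ∎

## 4. Small solutions follow the Burgers equation

In this section $T$ is large, all times are at most $T$, and $T^{-1/2}\le\delta\le T^{-\sigma}$ for some fixed $\sigma>0$. We write $X\lessapprox Y$, or $X=\tilde O(Y)$, if $|X|\le C(\log T)^CY$.

Call $(s,x)$ *good* if $s\ge\delta^{-2}$ and $|U|\le\delta$ on $[s-\delta^{-2},s]\times[x-\delta^{-2},x+\delta^{-2}]$. Put $\ell=\delta^{-2/3}$. A bar denotes convolution in $x$ with a standard mollifier supported in $[-\ell,\ell]$.

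### 4.1 The reduced equations

**Lemma 4.** If $(s,x)$ is good and $|x'-x|\le\ell$, then $|U_x(s,x')|\le C\delta$ and
$$|U(s,x')-U(s,x)|+|(u-h)(s,x')|\lessapprox\delta^{4/3}.$$

*Proof.* We shrink the defining box by fixed factors as needed. Equation (7) gives $|h|\le C\delta$, hence $|n_x|\le C\delta$. The parabolic gradient estimate then gives $|u_x|\le C\delta$.

Let $\chi$ be a spatial cutoff at scale $\delta^{-2}$. Then
$$(\chi U)_t=\mathcal A(\chi U)+\partial_xO(\delta^2)+O(\delta^3),\qquad \widehat{\mathcal A}(\xi)=\begin{pmatrix}0&i\xi\\ i\xi&-\xi^2\end{pmatrix}.$$
The eigenvalues are $-\xi^2/2\pm i\xi\sqrt{1-\xi^2/4}$. The eigenprojections are smooth for $|\xi|\le1$. For $|\xi|\ge\frac12$ we have $|e^{t\widehat{\mathcal A}}|\le Ce^{-ct}$, and hence $|\partial_\xi e^{t\widehat{\mathcal A}}|\le C|\xi|te^{-ct}$.

Let $P_\nu$ be the dyadic frequency projections. Use $\|\check f\|_1\le C\|f\|_2^{1/2}\|f'\|_2^{1/2}$, after factoring out the translations $e^{\pm i\xi t}$ at low frequency. This gives
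$$\|e^{t\mathcal A}P_\nu\|_{L^\infty\to L^\infty}\le\begin{cases}Ce^{-c\nu^2t},&\nu<1,\\ C\nu e^{-ct},&\nu\ge1.\end{cases}$$
Duhamel's formula over a time comparable to $\delta^{-2}$, together with the bounds for $U$ and $U_x$, yields
$$\|P_\nu(\chi U)\|_\infty\le C\begin{cases}\min(\delta,\ \delta^2/\nu),&\nu<1,\\ \min(\delta^2\nu^2,\ \delta/\nu),&\nu\ge1.\end{cases}$$
Multiply by $\min(1,\nu\ell)$ and sum. The oscillation of $U$ at scale $\ell$ is $\tilde O(\delta^{4/3})$, throughout a smaller box.

Finally, $u-\bar u=\tilde O(\delta^{4/3})$ and $\bar u_t=O(\delta/\ell)$ there. By (7), $h$ is an exponentially weighted average of past values of $u$. This gives the bound for $u-h$. ∎

Put
$$k=\frac{\gamma+1}8,\qquad \hat u=\bar h+\tfrac12\bar n_x,\qquad w=\hat u-\bar n,\qquad z=\hat u+\bar n .$$
We have the exact relations
$$\bar n_t=\bar u_x,\qquad \hat u_t+(\bar p-\tfrac12\bar u_x)_x=0,\qquad \bar u-\hat u=\partial_x\big(\overline{\ln v}-\tfrac12\bar n\big).$$
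Also $p=p_*-n+4kn^2+O(n^3)$. At good points, Lemma 4 therefore gives
$$\begin{aligned}w_t+\big(w+k(w-z)^2-\tfrac12w_x+\tilde O(\delta^{7/3})\big)_x&=0,\\ z_t+\big(-z+k(w-z)^2-\tfrac12z_x+\tilde O(\delta^{7/3})\big)_x&=0,\end{aligned} \tag{16}$$
and
$$|w-(u-n)|+|z-(u+n)|\lessapprox\delta^{4/3},\qquad |w_x|+|z_x|\lessapprox\delta^2. \tag{17}$$

The coupling terms in (16) are as large as the Burgers terms. To remove them we use the energies of the two families. With $\Pi^*=-\int_1^v(s-1)p'(s)\,ds$,
$$(un)_t-\big(\tfrac12u^2+\Pi^*+n\rho u_x\big)_x=-\rho n_xu_x .$$
Let $e_\pm=2\,\overline{E\mp un}$ and $D_\pm=2\,\overline{D\mp\rho n_xu_x}$. Using (11) and Lemma 4, at good points,
$$\partial_te_\pm+\partial_x\big(\pm e_\pm+\tilde O(\delta^{7/3})\big)=-D_\pm,\qquad (e_+,e_-)=(w^2,z^2)+\tilde O(\delta^{7/3}). \tag{18}$$
For the viscous fluxes we used $\overline{fu_x}=f\bar u_x+\tilde O(\delta^{7/3})$, with $f=\rho u$ or $f=\rho n$. Moreover,
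$$|\partial_xe_\pm|\le C\delta^{8/3},\qquad -C\delta\bar D\le D_\pm\le C\bar D,\qquad D_++D_-=4\bar D .$$
Integrate the sum of the two equations (18) over a rectangle of good points with sides $O(L)$. This gives
$$\iint\bar D\le C\delta^2L. \tag{19}$$

### 4.2 Comparison with a Hamilton–Jacobi equation

Consider the potential form of the Burgers equation,
$$V_s+kV_y^2=\tfrac12V_{yy}. \tag{20}$$
On Lipschitz data, its flow is a contraction in $L^\infty$ and preserves upper and lower bounds for $V_y$. It satisfies Oleinik's inequality $V_{yy}\le1/(2ks)$. Hence, for $l>0$,
$$\frac{V(y+l)-V(y)}l-\frac{Cl}s\le V_y(y)\le\frac{V(y)-V(y-l)}l+\frac{Cl}s. \tag{21}$$

For $\tau\ge\delta^{-2}$ put $H=\delta\tau\log^2T$. Consider the strip
$$\Sigma=\{(s_0+s,\ x_0+s+y):\ 0\le s\le\tau,\ |y|\le2H\}$$
with coordinates $(s,y)$. Let $W,Z$ be space-time potentials of the two conservation laws (16). Thus $W_y=w$ and $Z_y=z$. Normalize $Z(0,0)=0$.

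**Lemma 5.** Suppose all points of $\Sigma$ are good. Let $V$ solve (20) with $C\delta$-Lipschitz data equal to $W(0,\cdot)$ on $[-2H,2H]$. Then, with $y_*=kZ(\tau,0)$ and some constant $c$,
$$\sup_{|y|\le H}|W(\tau,y)-V(\tau,y+y_*)-c|\lessapprox\delta^{7/3}\tau+\iint_\Sigma\bar D .$$

*Proof.* In these coordinates,
$$W_s=-k(w-z)^2+\tfrac12w_y+\tilde O(\delta^{7/3}),\qquad Z_s=2z+\tilde O(\delta^2).$$
Set $Y=y+kZ(s,y)$ and define
$$\widetilde W(s,Y)=W(s,y)+\frac k2\int_0^ye_-(s,y')\,dy'+k\int_0^se_-(s',0)\,ds' .$$
By (18), the $s$-derivative of the two added terms is $kz^2+\tilde O(\delta^{7/3}+\int\bar D\,dy)$. This cancels the term $-kz^2$. The change of variable cancels the term $2kwz$.

Also $\widetilde W_Y=(w+\frac k2e_-)/(1+kz)=w+O(\delta^2)$ and $\widetilde W_{YY}=w_y+\tilde O(\delta^{8/3})$. Therefore
$$\widetilde W_s+k\widetilde W_Y^2-\tfrac12\widetilde W_{YY}=\tilde O\Big(\delta^{7/3}+\int_{-2H}^{2H}\bar D\,dy\Big).$$
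Since $|Y-y|\le C\delta\tau$, this equation holds for $|Y|\le7H/4$. Up to a function of $s$ that vanishes at $s=0$, we have
$$\widetilde W(s,y+kZ(s,0))=W(s,y)+O(\delta^2H).$$

The difference $\widetilde W-V$ solves a linear parabolic equation with drift $O(\delta)$. It is $O(\delta^2H)$ initially, and at most $\tau+\tilde O(\iint_\Sigma\bar D)$ in size on $|Y|=7H/4$. As a barrier, take the sum of the initial error, the time integral of the source bound, the lateral term $\tilde O(\iint_\Sigma\bar D)$, and
$$\tau e^{Cs/\tau}\,\frac{\cosh\big(Y/(\delta\tau)\big)}{\cosh\big(7H/(4\delta\tau)\big)} .$$
The last function is a supersolution because $\delta^2\tau\ge1$. For $|Y|\le5H/4$ it is $O(\tau e^{-\frac12\log^2T})$, which is negligible. ∎

The bound (19) is too weak to make Lemma 5 useful on every strip. However, Lemma 5 is effective on most strips, and this improves (19) on all of them.

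**Lemma 6.** If all points of $[s_0,s_0+\tau]\times[x_0-2\tau,x_0+2\tau]$ are good, then $\iint_\Sigma\bar D\lessapprox\delta^{13/6}\tau$.

*Proof.* Cover $\Sigma$ by $O(\tau/L)$ squares of side $L=\delta^{2/3}\tau$ within its time range. By (19), the squares starting before $s_0+\delta^{1/3}\tau$ contribute $O(\delta^{7/3}\tau)$. It suffices to bound the integral over any other square $[s_1,s_1+L]\times I$ by $\tilde O(\delta^{13/6}L)$.

Write $A_lw(x)=l^{-1}\int_x^{x+l}w$ and $l_*=\delta^{5/6}L$. Let $3I$ be the concentric interval of triple length. We first show that, at time $s_1$,
$$\int_{3I}|w-A_{l_*}w|\,dx\lessapprox\delta^{7/6}L. \tag{22}$$
For $l\le2\delta^{-5/6}$, (17) gives $|w-A_lw|\lessapprox\delta^{7/6}$.

For $\delta^{-5/6}\le l\le l_*$, put $\tau'=\delta^{-7/6}l\in[\delta^{-2},\delta^{1/3}\tau]$. Consider an interval $I'\subset3I$ of length $L'=\delta^{1/3}\tau'\le L$. Cover it by the central parts of strips of duration $\tau'$ ending at time $s_1$. We can use about $L'/H'$ strips with bounded overlap, where $H'=\delta\tau'\log^2T$.

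By (19), their total dissipation is $O(\delta^2\tau')$. So the mean of their errors in Lemma 5 is $\tilde O(\delta^{7/3}\tau')$. Now
$$A_{2l}w-A_lw=\frac{W(x+2l)-2W(x+l)+W(x)}{2l}.$$
By Oleinik's inequality, the mean over $I'$ of its positive part is
$$\tilde O\big(l/\tau'+\delta^{7/3}\tau'/l\big)=\tilde O(\delta^{7/6}).$$
Its signed mean is $O(\delta l/L')=O(\delta^{11/6})$. Hence the mean of its absolute value is $\tilde O(\delta^{7/6})$. Covering $3I$ by such intervals and summing over the $O(\log T)$ dyadic values of $l$ proves (22).

By (16) and (17), $(\partial_t+\partial_x)A_{l_*}w=\tilde O(\delta^2/l_*)$. Together with (22) at times $s_1$ and $s_1+L$, this gives
$$\int_{3I}|w(s_1+L,x+L)-w(s_1,x)|\,dx\lessapprox\delta^{7/6}L .$$
Integrate (18) for $e_+$ over the parallelogram swept out by $3I$ moving at speed $1$. The integral of $D_+$ over it is $\tilde O(\delta^{13/6}L)$.

This parallelogram contains our square, and $D_+\ge-C\delta\bar D$. By (19), the same upper bound holds on the square. The symmetric argument treats $D_-$, and we add the two bounds. ∎

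Set $a=\delta^{13/12}$. Under the hypothesis of Lemma 6, the error in Lemma 5 is $\tilde O(a^2\tau)$.

### 4.3 From primitives to pointwise values

**Proposition 7.** Let $\delta^{-2}\le\tau\le t-\delta^{-2}$, and suppose $|U|\le\delta$ on
$$\{(s,x'):\ t-\tau-\delta^{-2}\le s\le t,\quad |x'-x|\le\delta^{-3}(1+t-s)\}.$$
Suppose that, on $|x'-(x-\tau)|\le2\delta\tau\log^2T$, a primitive of $w(t-\tau,\cdot)$ is within $\varepsilon$ of a function whose slopes lie in an interval $\mathcal I\subset[-C\delta,C\delta]$. Then
$$\operatorname{dist}\big((u-n)(t,x),\ \mathcal I\big)\lessapprox a+\sqrt{\varepsilon/\tau}.$$

*Proof.* Split $[t-\tau,t]$ into consecutive intervals of lengths $\tau_i=2^{-i}\tau_0$, the last of length between $\delta^{-2}$ and $3\delta^{-2}$. On each, use the strip around the line of speed $1$ through $(t,x)$. The widths satisfy $H_i=2H_{i+1}$, and Lemma 6 applies to every strip.

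Suppose that at the start of step $i$, on $|y|\le2H_i$, we have $W=f+r$ with $f'\in\mathcal I_i$ and $|r|\le\varepsilon_i$. Extend $f$ with slopes in $\mathcal I_i$ and $r$ by constants. Solve (20) with these data.

The solution remains within $\varepsilon_i$ of a function with slopes in $\mathcal I_i$. By (21), its own slopes at the end of the step lie within $C\sqrt{\varepsilon_i/\tau_i}$ of $\mathcal I_i$. They also remain in a fixed interval $[-C\delta,C\delta]$. Let $\mathcal I_{i+1}$ be their range. Lemmas 5 and 6 give the hypothesis for the next step, with $\varepsilon_{i+1}\lessapprox a^2\tau_i$.

There are $O(\log T)$ steps. So the final interval lies within $\tilde O(a+\sqrt{\varepsilon/\tau})$ of $\mathcal I$, and the final error is $\tilde O(a^2\delta^{-2})$. Take a difference quotient of $W$ over the length $a\delta^{-2}$ and use (17). ∎

By symmetry, the same statement holds for $u+n$.

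## 5. Proof of Theorem B

### Step 1. Some algebraic decay

Fix a large $t$ and any $x_0$, and take $t_1$ from Proposition 3. Put $T=2t$ and $\delta=t^{-\sigma}$, with $\sigma=\min(\sigma_0,\alpha)/10$. Apply (12) with $R=\delta^{-2}$, and then (13). The tails of the weight are negligible because $E\le Ct$. We obtain
$$|U|\le\delta^2\quad\text{on }[t_1+1,\ t_1+4\delta^{-2}]\times\{|x-x_0|\le\tfrac12t^{1+\alpha}\}. \tag{23}$$
Let
$$s_i=t_1+4\delta^{-2}+i,\qquad X_i=\tfrac14t^{1+\alpha}-4\delta^{-3}i,\qquad \delta'=\delta^{14/13}.$$
Note that $X_i>0$ for $i\le t$. We show by induction, as long as $s_i\le t+1$, that
$$|U|\le\delta'\quad\text{on }[t_1+1,s_i]\times\{|x-x_0|\le X_i\}.$$

The case $i=0$ is (23). Assume the statement up to $i$. By (7), $|h|\le C\delta'$ at time $s_i-1$ on the same window. Then (12) with $R=1$, and (13), give $|U|\le C\delta'\le\delta$ on $[s_i,s_{i+1}]\times\{|x-x_0|\le X_i-\delta^{-3}\}$.

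So the cone hypothesis of Proposition 7 holds at every point of $[s_i,s_{i+1}]\times\{|x-x_0|\le X_{i+1}\}$, with base time $t_1+3\delta^{-2}$. By (23) we may take $\varepsilon=0$ and $\mathcal I=[-C\delta^2,C\delta^2]$. This gives $|U|\lessapprox\delta^{13/12}$, which is less than $\delta'$ for large $t$. The induction closes.

In particular $|U(t,x_0)|\le t^{-\sigma}$. Write $\beta_*=\alpha/(1+\alpha)<\frac12$. Since $x_0$ was arbitrary, for some $\beta\in(0,\beta_*]$,
$$\|U(s)\|_\infty\le C(1+s)^{-\beta}. \tag{24}$$

### Step 2. Improving the exponent

Assume (24), and let $\mathcal W(s,\cdot)$ be a primitive of $(u-n)(s,\cdot)$. For large $s$, all points with time in $[s,2s]$ are good for $\delta=Cs^{-\beta}$. By (16) and (17), the potential $W$ changes by $\tilde O(s^{1-2\beta})$ along each line of speed $1$ during this time. At each time it differs from $\mathcal W$ by a constant plus $O(\delta\ell)=O(1)$. Summing over dyadic times gives
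$$\operatorname*{osc}_y\big(\mathcal W(s,y+s)-\mathcal W(0,y)\big)\lessapprox s^{1-2\beta}. \tag{25}$$
The analogous estimate holds for $u+n$.

Now fix a large $t=T$ and put
$$\sigma=\beta/30,\qquad s_0=t^{1-\sigma},\qquad s_1=t-s_0,\qquad \delta=Cs_0^{-\beta}.$$
All points with time in $[s_0,t]$ are good. Let $V$ solve (20) for $s\ge s_0$, with $V_y(s_0,y)=w(s_0,s_0+y)$.

Given $y$, apply Lemmas 5 and 6 along the line $x=y+s$, $s_0\le s\le s_1$. Then apply Proposition 7 with $\tau=s_0$ and $\varepsilon\lessapprox a^2t$. The resulting error is $\tilde O(at^{\sigma/2})$, which is at most $t^{-\beta-\sigma}$. Thus
$$\big|(u-n)(t,t+y)-V_y(s_1,\,y+y_*+y')\big|\le t^{-\beta-\sigma} \tag{26}$$
for some $y'$ with $|y'|\le2\delta s_0\log^2t=o(t^{1-\beta})$.

By (2), (25) and the contraction property,
$$|V(s_1,y+l)-V(s_1,y)|\le Cl^{1-\alpha}+\tilde O(s_0^{1-2\beta}).$$
So (21) gives
$$\|V_y(s_1)\|_\infty\le C\big(l/t+l^{-\alpha}\big)+\tilde O(s_0^{1-2\beta}/l).$$
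Take $l=t^{1-\beta'}$, where
$$\beta'=\min\{\beta_*,\ \beta+\sigma(1-2\beta)/3\}.$$
The first two terms are $O(t^{-\beta'})$, and the last is smaller by a power of $t$. By (26) and symmetry, (24) holds with $\beta'$ in place of $\beta$.

Until $\beta_*$ is reached, the increments are bounded below. So finitely many iterations give $\beta=\beta_*$, which proves (3).

### Step 3. The profile

Run Step 2 with $\beta=\beta_*$. We first bound the shift $y_*=k\big(Z(s_1,y+s_1)-Z(s_0,y+s_0)\big)$, where $Z$ is now written in the original coordinates. By (16), $(\partial_t-\partial_x)Z=\tilde O(\delta^2)$. Using (2) and the analogue of (25) for $u+n$, we get
$$y_*=k\int_{y+s_0}^{y+2s_1-s_0}z(s_0,x)\,dx+\tilde O(\delta^2t)=\tilde O\big(t^{1-\alpha}+\delta^2t\big)=o(t^{1-\beta}).$$

Define $V^t(\vartheta,Y)=t^{2\beta-1}V(s_0+\vartheta t,\ t^{1-\beta}Y)$. It solves (20) with the viscosity $\frac12$ replaced by $\frac12t^{2\beta-1}$, which tends to $0$.

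We have $(1-\alpha)(1-\beta)=1-2\beta$. So by (25), after subtracting a constant, the initial data of $V^t$ converge locally uniformly to $G$ and are bounded by $C(1+|Y|)^{1-\alpha}$. Laplace's method in the Hopf–Cole formula for (20) gives
$$V^t\big((s_1-s_0)/t,\ \cdot\big)\to\mathcal V\quad\text{locally uniformly}.$$

These functions are uniformly semiconcave by Oleinik's inequality. Hence, if $\mathcal V$ is differentiable at $y$, their derivatives at any points tending to $y$ converge to $\mathcal V'(y)$. Applying (26) at the point $yt^{1-\beta}$ proves (4).

Finally, $\mathcal V-G$ is bounded because $G$ is Hölder continuous. If $(\kappa_+,\kappa_-)\ne(0,0)$, then $G$ is unbounded, so $\mathcal V'\not\equiv0$. Thus (4) gives the matching lower bound for (3). ∎
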